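\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.05in]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bR}{\mathbf R}
\newcommand{\bS}{\mathbf S}
\newcommand{\sP}{\mathsf\Psi}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\htt}{ht}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\GKdim}{GKdim}

\newtheorem{intro}{Theorem}
\newtheorem*{question}{Question}
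\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem*{Example}{Example}
\numberwithin{equation}{section}

\title{The primitive spectrum of shifted Yangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we classify the primitive ideals of the Yangian of an arbitrary simple Lie algebra, and more generally of every shifted Yangian $Y_\mu$. The non-zero ones are in bijection with the finite-dimensional simple modules $V$ over the algebras $Y_\nu$ with $\nu\geq\mu$. The quotient attached to $V$ is birational to the algebra of matrices of size $\dim V$ over a Weyl algebra, which determines its Goldie rank and its Gelfand--Kirillov dimension. In simply-laced type, we deduce that every simple $Y_\mu$-module is either faithful or a module over a truncated shifted Yangian, and that the truncations are exactly the proper primitive quotients without zero divisors. We also prove analogues of the theorems of Duflo and Joseph, in which left cells are replaced by the components of the monomial crystal.
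\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Shifted Yangians and their ideals}
Let $\fg$ be a simple Lie algebra over $\C$. Drinfeld's Yangian $Y=Y_0$ belongs to a family of algebras $Y_\mu$, the \emph{shifted Yangians}, indexed by the coweights of $\fg$ \cite{BK,BFN19,FKPRW}. They have remarkable quotients $Y^\la_\mu(\bR)$, the \emph{truncated shifted Yangians}, which quantize slices in the affine Grassmannian and are quantized Coulomb branches \cite{KWWY14,BFN19}.

For simply-laced $\fg$, the recent work of Kamnitzer--Labelle--Leroux-Lapierre--Pinet--Weekes \cite{KLLPW} shows how completely the truncations govern category $\cO$. Each simple object descends to one of them, and they filter the Grothendieck ring by spaces of sections of line bundles on the bi-infinite Bott--Samelson variety. That paper also determines which truncations surject onto which, and on which simple objects a truncation acts faithfully \cite[\S\S5.4--5.5]{KLLPW}. The last two results concern particular two-sided ideals of $Y_\mu$. They lead to a more basic question, which makes no reference to a category of modules.

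\begin{question}
What are the annihilators of the simple $Y_\mu$-modules?
\end{question}

For enveloping algebras of semisimple Lie algebras, this is Dixmier's problem, and its solution rests on the theorems of Duflo and Joseph \cite{Duf,Jos78}. The usual starting points of that theory are missing here. The algebra $Y_\mu$ has infinite Gelfand--Kirillov dimension, the Yangian has trivial centre, and it is not clear a priori that a primitive quotient has any finiteness property. We answer the question for all $\fg$ and all $\mu$.

\subsection{The classification}
For each node $i$ of the Dynkin diagram, the algebra $Y_{-\alpha_i^\vee}$ acts on the algebra of functions on $\C^\times$ by differential operators. Composing a shifted coproduct with this action gives a map
\[
\varphi_i:Y_\mu\longrightarrow D_i\otimes Y_{\mu+\alpha_i^\vee},\qquad D_i\cong D(\C^\times).
\]
Let $\nu\geq\mu$, and let $V$ be a finite-dimensional simple $Y_\nu$-module. Choose a word $\bi=(i_1,\dots,i_n)$ with $\nu-\mu=\alpha^\vee_{i_1}+\dots+\alpha^\vee_{i_n}$. Iterating the above maps, we obtain an ideal
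\begin{equation}\label{eq:J}
J_\mu(V)=\Ker\big(Y_\mu\to D_{i_1}\otimes\dots\otimes D_{i_n}\otimes\End V\big).
\end{equation}

\begin{intro}\label{A}
The ideal $J_\mu(V)$ does not depend on $\bi$. The map $V\mapsto J_\mu(V)$ is a bijection
\[
\bigsqcup_{\nu\geq\mu}\{\text{finite-dimensional simple $Y_\nu$-modules}\}/{\cong}\ \ \longrightarrow\ \ \{\text{non-zero primitive ideals of $Y_\mu$}\}.
\]
The zero ideal of $Y_\mu$ is also primitive.
\end{intro}

Only dominant $\nu$ contribute, and the modules on the left are parametrized by their highest $\ell$-weights (see \cite{HZ}). The primitive quotients are then easy to describe.

\begin{intro}\label{B}
Let $V$ be as above and $n=\htt(\nu-\mu)$. An iterated Ore localization of $Y_\mu/J_\mu(V)$ is isomorphic to $D((\C^\times)^n)\otimes\End V$. Hence $Y_\mu/J_\mu(V)$ is a prime Goldie ring of Goldie rank $\dim V$. Its Goldie field is the $n$th Weyl skew field, and its Gelfand--Kirillov dimension is $2n$.
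\end{intro}

\begin{Example}
Take $\fg=\mathfrak{sl}_2$ and $\mu=0$. The coweight $\nu=0$ gives the primitive ideals of finite codimension. The one-dimensional $Y_{\alpha^\vee}$-modules form a two-parameter family. They give the kernels of the evaluation maps from $Y$ to the central quotients of $U(\mathfrak{sl}_2)$.
\end{Example}

\subsection{Truncations and category $\cO$}
In this subsection $\fg$ is simply-laced, so that the results of \cite{KLLPW} are available. Write $L(\sP_\bR)$ for the one-dimensional $Y_\la$-module attached to a set of parameters $\bR$ of coweight $\la$. Write $\cB(\la,\bR)$ for the product monomial crystal, and $V(\nu)$ for the simple $\fg^\vee$-module of highest weight $\nu$.

\begin{intro}\label{C}
\leavevmode
\begin{enumerate}
\item The kernel of $Y_\mu\twoheadrightarrow Y^\la_\mu(\bR)$ is $J_\mu(L(\sP_\bR))$. These kernels are exactly the non-zero completely prime primitive ideals of $Y_\mu$.
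\item A simple $Y_\mu$-module is either faithful or a module over a truncation $Y^\la_\mu(\bR)$.
\item For integral $\bR$, the primitive ideals of $Y^\la_\mu(\bR)$ are in bijection with the connected components of $\cB(\la,\bR)$ whose highest weight $\nu$ satisfies $\nu\geq\mu$.
\end{enumerate}
\end{intro}

Part (1) characterizes the truncations without reference to difference operators or Coulomb branches. Part (2) extends \cite[Corollary 4.26]{KLLPW} from category $\cO$ to all modules. By the Borel--Weil theorem of \cite{KLLPW}, part (3) counts primitive ideals by the simple constituents of $H^0(\mathcal Z_\infty,\mathcal L_{\la,\bR})$.

\begin{intro}\label{D}
\leavevmode
\begin{enumerate}
\item Let $L(\psi)$ be a simple object of $\cO_\mu$ with $\psi$ integral. Let $\psi^{\rm top}$ be the highest element of the component of $\psi$ in the monomial crystal. Then $\Ann L(\psi)=J_\mu(L(\psi^{\rm top}))$. Thus two such modules have the same annihilator if and only if they lie in the same component.
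\item Let $V$ be any finite-dimensional simple $Y_\nu$-module with $\nu\geq\mu$. Then $J_\mu(V)$ is the annihilator of a simple object of $\cO_\mu$ if and only if $\mu$ is a weight of $V(\nu)$. In particular, every non-zero primitive ideal of the Yangian is the annihilator of a simple object of $\cO_0$.
\end{enumerate}
\end{intro}

We do not prove Theorems \ref{C} and \ref{D} outside simply-laced type. For inclusions between primitive ideals, we give a reduction (Corollary \ref{cor:incl}) but no combinatorial rule.

\subsection{Ingredients and earlier work}
The proof of Theorem \ref{A} has three steps.
\begin{enumerate}
\item The map $\varphi_i$ becomes an isomorphism once the generator $e_{i,1}$ is inverted. Hence an ideal modulo which $e_{i,1}$ is not a zero divisor comes from $Y_{\mu+\alpha_i^\vee}$.
\item For dominant $\mu$, every proper quotient of $Y_\mu$ has polynomial growth. This forces the process in (1) to stop.
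\item If every $e_{i,1}$ is a zero divisor in a primitive quotient, then this quotient is finite-dimensional.
\end{enumerate}
Step (3) is the delicate one, since no chain condition is available. We derive it from a trace identity for supersymmetric power sums.

Splitting off Weyl algebras by localization is a classical method \cite[\S4.7]{Dix}, \cite{Jos77}. The map $\varphi_i$ is due to Kamnitzer--Pham--Weekes \cite{KPW}. They proved the classical limit of step (1) for all $\mu$, and a weaker form of the quantum statement. We use their classical theorem to see that $\varphi_i$ is injective. Step (2) is the analogue of a theorem of Biswal--Sierra on current algebras \cite{BS}, and our proof adapts their use of Poisson ideals and leading monomials. Step (3) borrows a device from Ritt's differential algebra and a criterion of Martindale \cite{Mar}.

The principle that primitive ideals should come from finite-dimensional modules over quantized slices is due to Premet and Losev, in the setting of $W$-algebras \cite{Pre,Los}. For $U(\mathfrak{gl}_n)$, the counterparts of Theorems \ref{B}, \ref{C}(1) and \ref{D} are theorems of Premet \cite{Pre}, M\oe glin \cite{Moe}, and Duflo and Joseph \cite{Duf,Jos78}. The Gelfand--Kirillov dimensions of the simple objects of $\cO$ were computed in \cite{KWWY24}.

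\subsection{Outline of the paper}
\emph{Section \ref{s:Y}} collects the facts we need about shifted Yangians. \emph{Section \ref{s:loc}} carries out step (1). \emph{Section \ref{s:Cartan}} recovers $V$ from the ideal \eqref{eq:J}. \emph{Sections \ref{s:growth} and \ref{s:zero}} carry out steps (2) and (3). Theorems \ref{A} and \ref{B} are proved in \emph{Section \ref{s:proof}}, and Theorems \ref{C} and \ref{D} in \emph{Section \ref{s:O}}.

\subsection{Notation}
Let $I$ be the set of nodes and let $\fg=\fn_-\oplus\fh\oplus\fn$ be the triangular decomposition. Put $b_{ij}=(\alpha_i,\alpha_j)$, where short roots have square length $2$. Put also $d_i=b_{ii}/2$ and $a_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle=b_{ij}/d_i$. We write $\nu\geq\mu$ if $\nu-\mu$ is a sum of simple coroots. The weight of a word $\bi$ is $\wt\bi=\sum_l\alpha^\vee_{i_l}$.

Ideals are two-sided. All our algebras have countable dimension. Hence the endomorphisms of a simple module are scalars, and the Nullstellensatz holds for the commutative ones.

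\section{Shifted Yangians}\label{s:Y}
This section recalls the presentation of $Y_\mu$, a filtration, and the shifted coproducts. We take $\hbar=2$, as in \cite{KLLPW}.

\subsection{Definition}
The algebra $Y_\mu$ is generated by elements $e_{i,r},f_{i,r},h_{i,p}$ with $i\in I$, $r\geq1$ and $p\in\Z$. The $h_{i,p}$ commute, and
\[
h_i(u)=\sum_ph_{i,p}u^{-p}=u^{\langle\mu,\alpha_i\rangle}+\text{lower powers of }u .
\]
The remaining relations are the Serre relations and
\begin{align*}
[e_{i,r},f_{j,s}]&=2\delta_{ij}h_{i,r+s-1},\\
[h_{i,p+1},e_{j,r}]-[h_{i,p},e_{j,r+1}]&=b_{ij}(h_{i,p}e_{j,r}+e_{j,r}h_{i,p}),\\
[e_{i,r+1},e_{j,s}]-[e_{i,r},e_{j,s+1}]&=b_{ij}(e_{i,r}e_{j,s}+e_{j,s}e_{i,r}),
\end{align*}
together with the last two for the $f$'s, with $-b_{ij}$ in place of $b_{ij}$. Put $e_i(u)=\sum_re_{i,r}u^{-r}$ and $f_i(u)=\sum_rf_{i,r}u^{-r}$.

The algebra $Y_\mu$ is graded by the root lattice. It has an anti-involution exchanging $e_{i,r}$ with $f_{i,r}$ and fixing $h_{i,p}$. It has a PBW basis and a triangular decomposition $Y_\mu=Y^-\otimes Y^0\otimes Y^+$, where $Y^0$ is a polynomial ring \cite[\S3]{FKPRW}.

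\subsection{The Cartan subalgebra}
Let $\sigma$ be the operator $e_{j,r}\mapsto e_{j,r+1}$. By the relations, conjugation by $h_i(u)$ acts on the span of the $e_{j,r}$ by $(u-\sigma+b_{ij})/(u-\sigma-b_{ij})$. It acts by the inverse on the span of the $f_{j,r}$. The coefficient of $u^{-k-1}$ in the logarithm of this fraction is $2b_{ij}\sigma^k$ plus lower powers of $\sigma$.

Since $(b_{ij})$ is invertible, there are linear combinations $p_{i,k}$ ($k\geq0$) of the coefficients of the series $\log(u^{-\langle\mu,\alpha_j\rangle}h_j(u))$, independent of $\mu$, with
\begin{equation}\label{eq:p}
[p_{i,k},e_{j,r}]=\delta_{ij}e_{j,r+k},\qquad [p_{i,k},f_{j,r}]=-\delta_{ij}f_{j,r+k}.
\end{equation}
They freely generate $Y^0$. Taking $k=0$ shows that all ideals of $Y_\mu$ are graded.

An \emph{$\ell$-weight} is a character $\psi$ of $Y^0$, which we view as the tuple of series $\psi(h_i(u))$. Such tuples are multiplied componentwise. The series
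\[
P^\psi_i(t)=\sum_{k\geq0}\psi(p_{i,k})\,t^k/k!
\]
determine $\psi$, and they satisfy $P_i^{\psi\psi'}=P_i^\psi+P_i^{\psi'}$. Every $\psi$ is the highest $\ell$-weight of a simple module $L(\psi)$. Finite-dimensional simple modules are of this form, and all their $\ell$-weights are tuples of rational functions \cite[\S3]{HZ}.

\begin{Lemma}\label{lem:ef}
Suppose that $m=\langle\mu,\alpha_i\rangle\geq0$, and put $\delta=\ad f_{i,1}$. Then $\delta^{m+2}(e_{i,1})$ is a non-zero multiple of $f_{i,1}^{\,m+1}$, and $\delta^{m+3}(e_{i,1})=0$.
\end{Lemma}

\begin{proof}
With $b=b_{ii}$, the relations give $\delta h_i(u)=2b\,f_i(u+b)h_i(u)$ and $\delta f_i(u)=b\,f_i(u)^2$. Hence
\[
\delta^nh_i(u)=(n+1)!\,b^nf_i(u+b)^nh_i(u).
\]
The product $f_i(u+b)^nh_i(u)$ starts with $f_{i,1}^nu^{m-n}$. Since $\delta e_{i,1}=-2h_{i,1}$, it remains to take the coefficient of $u^{-1}$ for $n=m+1$ and $n=m+2$.
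\end{proof}

\subsection{A filtration}
For a dominant coweight $\nu$, consider the Lie algebra
\[
\fa=\fn[t]\oplus\fh[t]\oplus\bigoplus_{\beta>0}t^{\langle\nu,\beta\rangle}\fg_{-\beta}[t]\ \subseteq\ \fg[t].
\]
The following form of the PBW theorem interpolates between the two usual filtrations.

\begin{Lemma}\label{lem:PBW}
The algebra $Y_\nu$ has a filtration by finite-dimensional subspaces $F_a$, $a\in\frac12\Z_{\geq0}$, with $[F_a,F_b]\subseteq F_{a+b-1/2}$ and $\gr Y_\nu=S(\fa)$ as Poisson algebras. Here $yt^r$ has degree $r+\frac12$. The symbols of $e_{i,r}$, $f_{i,r}$ and $p_{i,k}$ are non-zero multiples of $e_it^{r-1}$, $f_it^{r-1+\langle\nu,\alpha_i\rangle}$ and $\varpi_i^\vee t^k$.
\end{Lemma}

\begin{proof}
Take the smallest algebra filtration that satisfies the commutator condition and gives the generators these degrees. In the defining relations, an anticommutator of two non-scalar generators has smaller degree than the commutators. So the symbols satisfy the usual presentation of $\fa$, and $S(\fa)$ surjects onto $\gr Y_\nu$. Thus $F_a$ is spanned by the ordered PBW monomials of degree at most $a$. These are linearly independent, so the surjection is bijective.
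\end{proof}

\subsection{Shifted coproducts}
There are algebra maps $\Delta:Y_{\mu_1+\mu_2}\to Y_{\mu_1}\otimes Y_{\mu_2}$ \cite[\S4]{FKPRW}. See \cite{HZ,KPW} for arbitrary $\fg$. They satisfy
\begin{equation}\label{eq:cop1}
\Delta(e_{i,r})=e_{i,r}\otimes1\qquad\text{for }1\leq r\leq-\langle\mu_1,\alpha_i\rangle.
\end{equation}
This is part of the definition if $\mu_1,\mu_2$ are antidominant, and it follows in general by applying shift morphisms that fix the $e_{i,r}$. Moreover, by \cite[Lemma 2.5]{HZ},
\begin{equation}\label{eq:cop2}
\begin{gathered}
\Delta(h_j(u))\equiv h_j(u)\otimes h_j(u),\qquad \Delta(f_j(u))\equiv1\otimes f_j(u),\\
\Delta(e_j(u))\equiv e_j(u)\otimes1+[h_j(u)\otimes e_j(u)]_-,
\end{gathered}
\end{equation}
modulo terms whose first factor has strictly negative weight. Here $[\ ]_-$ keeps the negative powers of $u$.

\section{Localization}\label{s:loc}
This section compares the ideals of $Y_\mu$ with those of $Y_{\mu+\alpha_i^\vee}$.

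\subsection{The isomorphism}
Let $D_i$ be generated by $x^{\pm1}$ and $w$, with $[w,x]=2d_ix$. This is the algebra $D(\C^\times)$, which is simple with centre $\C$. We grade it by the degree in $x$. The simplest GKLO representation is the map $Y_{-\alpha_i^\vee}\to D_i$ given by
\[
e_{j,r}\mapsto\delta_{ij}w^{r-1}x,\qquad f_{j,r}\mapsto-\delta_{ij}d_i^{-1}x^{-1}w^{r-1},\qquad h_j(u)\mapsto\zeta_{i,w}(u)_j,
\]
where
\[
\zeta_{i,w}(u)_i=\frac1{(u-w)(u-w-2d_i)},\qquad\zeta_{i,w}(u)_j=\prod_{s=0}^{-a_{ij}-1}(u-w+b_{ij}+2d_is)\quad(j\neq i).
\]
Composing it with $\Delta$ defines $\varphi_i:Y_\mu\to D_i\otimes Y_{\mu+\alpha_i^\vee}$. Write $x_i=e_{i,1}$.

We need the following facts from \cite{KPW} (see also \cite[\S5.4]{KLLPW}). For suitable exhaustive and separated filtrations, $\gr Y_\mu$ is the coordinate ring of a scheme $\mathcal W_\mu$. The map $\gr\varphi_i$ is the pullback along a multiplication map
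\[
\overline{\mathcal W}{}^0_{-\alpha_i^\vee}\times\mathcal W_{\mu+\alpha_i^\vee}\to\mathcal W_\mu,
\]
and this map is a dominant open immersion for every $\mu$. Consequently, \emph{$\varphi_i$ is injective}.

By \eqref{eq:cop2}, for $j\neq i$ the element $\varphi_i(x_j)$ has no component of positive degree in $x$. Its component of degree $0$ is
\begin{equation}\label{eq:xj}
\pm w^{-a_{ij}}\otimes x_j+\text{terms of lower degree in }w .
\end{equation}

\begin{Theorem}\label{thm:loc}
The operator $\ad x_i$ is locally nilpotent on $Y_\mu$, and $\varphi_i$ extends to an isomorphism
\[
Y_\mu[x_i^{-1}]\cong D_i\otimes Y_{\mu+\alpha_i^\vee}.
\]
\end{Theorem}

\begin{proof}
By \eqref{eq:cop1}, $\varphi_i(x_i)=x\otimes1$ and $\varphi_i(e_{i,2})=wx\otimes1$. The operator $\ad x$ is locally nilpotent on $D_i$, and $\varphi_i$ is injective. So $\ad x_i$ is locally nilpotent, the powers of $x_i$ form an Ore set, and $\varphi_i$ extends to an injection of $Y_\mu[x_i^{-1}]$.

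The image contains $D_i\otimes1$. Since $D_i$ is central simple, the image is $D_i\otimes B$ for a subalgebra $B\subseteq Y_{\mu+\alpha_i^\vee}$. So $B$ contains the coefficients, with respect to any basis of $D_i$, of each element of $\varphi_i(Y_\mu)$.

Now take components of degree $0$ in $x$, using \eqref{eq:cop2}. Those of $\varphi_i(f_j(u))$ and $\varphi_i(h_j(u))$ show that $B$ contains $Y^-$ and $Y^0$. That of $\varphi_i(e_{i,3})$ is $1\otimes x_i$, and \eqref{eq:xj} gives $x_j\in B$ for $j\neq i$. By \eqref{eq:p}, $B$ contains all the generators.
\end{proof}

\subsection{Reduction of ideals}
Let $A=Y_\mu/J$. Since $\ad x_i$ is locally nilpotent, the set
\[
T_i(A)=\{a\in A\mid x_i^ka=0\text{ for some }k\}=\{a\in A\mid ax_i^k=0\text{ for some }k\}
\]
is an ideal. We call $x_i$ \emph{regular modulo $J$} if $T_i(A)=0$. The same considerations apply to $f_{i,1}$, thanks to the anti-involution.

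\begin{Def}
A prime ideal $J$ is \emph{rational} if $A=Y_\mu/J$ has the following property. If $a\neq0$ and $ayb=bya$ for all $y\in A$, then $b\in\C a$.
\end{Def}

This is Martindale's criterion for the extended centroid to be $\C$.

\begin{Lemma}\label{lem:rat}
Primitive ideals are rational primes.
\end{Lemma}

\begin{proof}
The algebra $A$ acts faithfully on a simple module $M$, and this action is dense in $\End_\C M$. Let $a,b$ be as in the definition, and choose $v$ with $av\neq0$. If $bv\notin\C av$, there is $y\in A$ with $yav=0$ and $ybv=v$. Then $av=aybv=byav=0$, which is false. So $bv=c\,av$ with $c\in\C$. It follows that $(b-ca)yav=0$ for all $y$, whence $b=ca$.
\end{proof}

\begin{Proposition}\label{prop:red}
The map $J'\mapsto J=\varphi_i^{-1}(D_i\otimes J')$ is an isomorphism of posets from the ideals of $Y_{\mu+\alpha_i^\vee}$ onto the ideals of $Y_\mu$ modulo which $x_i$ is regular. The quotients $A'$ and $A$ satisfy $A[x_i^{-1}]=D_i\otimes A'$. Moreover:
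\begin{enumerate}
\item $J=0$ if and only if $J'=0$;
\item if $J$ is a rational prime, so is $J'$;
\item if $J'$ is primitive, so is $J$;
\item if $j\neq i$ and $x_j$ is regular modulo $J'$, then $x_j$ is regular modulo $J$;
\item if $A'$ contains a polynomial algebra in $n$ variables, then $A$ contains one in $n+1$ variables.
\end{enumerate}
\end{Proposition}

\begin{proof}
As $\ad x_i$ is locally nilpotent, the ideals of $Y_\mu[x_i^{-1}]$ correspond to the ideals of $Y_\mu$ modulo which $x_i$ is regular. As $D_i$ is central simple, they also have the form $D_i\otimes J'$. This proves the first assertions and (1).

For $a\in A'$, we have $x^N\otimes a\in A$ when $N$ is large. The conditions $aA'b=0$ and ``$ayb=bya$ for all $y\in A'$'' imply the same conditions for $x^N\otimes a$ and $x^N\otimes b$ in $A$. This gives (2). If $y_1,\dots,y_n$ are the variables in (5), take $x\otimes1$ and the elements $x^N\otimes y_l$. Part (4) follows from \eqref{eq:xj} by taking leading terms, first in $x$ and then in $w$.

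For (3), let $M'$ be a simple module with annihilator $J'$. Let $\mathscr W=D_i/D_i(x-1)$, a simple $D_i$-module on which $x-1$ is locally nilpotent. Then $\mathscr W\otimes M'$ is a simple module over $D_i\otimes Y_{\mu+\alpha_i^\vee}$, with annihilator $D_i\otimes J'$. On each vector, $x^{-1}$ acts as a polynomial in $x$. So this module remains simple over $Y_\mu$.
\end{proof}

We call $J'$ the \emph{reduction of $J$ at $i$}.

\begin{Lemma}\label{lem:neg}
If $\langle\mu,\alpha_i\rangle<0$, then $x_i$ is regular modulo every prime ideal of $Y_\mu$.
\end{Lemma}

\begin{proof}
The element $y=f_{i,-\langle\mu,\alpha_i\rangle}$ satisfies $[x_i,y]=2$. So $T=T_i(A)$ is a left module over a Weyl algebra, on which $x_i$ is locally nilpotent. This implies $x_iT=T$. If $T\neq0$, there is $a\neq0$ with $ax_i=0$. Then $aT=0$, which is impossible in a prime ring.
\end{proof}

\section{The Cartan spectrum}\label{s:Cartan}
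This section shows that $V$ can be read off from the ideal \eqref{eq:J}. As we do not know yet that this ideal is independent of $\bi$, we denote it by $J(\bi,V)$. Thus
\[
J(\emptyset,V)=\Ann V,\qquad J((i_1,\dots,i_n),V)=\varphi_{i_1}^{-1}\big(D_{i_1}\otimes J((i_2,\dots,i_n),V)\big).
\]
It is primitive by Proposition \ref{prop:red}(3).

For $w=(w_1,\dots,w_n)\in\C^n$, put $\zeta_w=\prod_l\zeta_{i_l,w_l}$. The set $Z_\beta=\{\zeta_w\mid w\in\C^n\}$ depends only on $\beta=\wt\bi$. By \eqref{eq:p}, we have $[p_{j,k},x]=\delta_{ij}w^kx$ in $D_i$. Solving this difference equation gives
\begin{equation}\label{eq:exp}
(1-e^{-2d_jt})\,P_j^{\zeta_w}(t)=\sum_{l\,:\,i_l=j}e^{w_lt}+\kappa_j(t),
\end{equation}
where $\kappa_j(t)$ depends on $\beta$ but not on $w$. So the coordinates of $\zeta_w$ are essentially the power sums of the $w_l$ of each colour. In particular, $Z_\beta$ is a closed irreducible subvariety of $\operatorname{Spec}Y^0$.

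\begin{Lemma}\label{lem:Z}
Let $m,m'$ be $\ell$-weights with $mZ_\beta\subseteq m'Z_{\beta'}$. Then $\beta\leq\beta'$. If $\beta=\beta'$, then $m=m'$.
\end{Lemma}

\begin{proof}
By \eqref{eq:exp}, there are series $c_j(t)$ with the following property. For each $w$ there is $w'$ such that, for all $j$,
\[
c_j(t)+\sum_{i_l=j}e^{w_lt}=\sum_{i'_l=j}e^{w'_lt}.
\]
So $c_j$ is a finite sum of exponentials with integer coefficients. Choose the $w_l$ distinct, and different from the exponents occurring in the $c_j$. Exponentials are linearly independent, so each $w_l$ occurs in $w'$, with the same colour. This gives $\beta\leq\beta'$. If equality holds, then $\zeta_w=\zeta_{w'}$, and so $m=m'$.
\end{proof}

For an ideal $J$, let $\Sigma(J)\subseteq\operatorname{Spec}Y^0$ be the zero set of $J\cap Y^0$.

\begin{Proposition}\label{prop:Sigma}
We have $\Sigma(J(\bi,V))=\bigcup_mmZ_{\wt\bi}$, where $m$ runs over the $\ell$-weights of $V$. Consequently, $J(\bi,V)$ is non-zero, and it determines $\wt\bi$ and the isomorphism class of $V$.
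\end{Proposition}

\begin{proof}
Let $\varphi$ be the map in \eqref{eq:J}. Its target is graded by the degrees $\kappa\in\Z^n$ in the $n$ copies of $x$, and we order $\Z^n$ lexicographically. By \eqref{eq:cop2}, for $y\in Y^0$,
\[
\varphi(y)=\varphi^0(y)+\text{terms of degree }\kappa<0 .
\]
Here $\varphi^0:Y^0\to\C[w_1,\dots,w_n]\otimes\End V$ is the action on $V$ twisted by $\zeta_w$. The zero set of $\Ker\varphi^0$ is $\bigcup_mmZ_{\wt\bi}$. So it is enough to show that $\varphi^0(y)=0$ implies $\varphi(y)=0$.

Suppose that $\varphi^0(y)=0$ and that $\varphi(y)$ has a leading term $c(w)x^\kappa$, with $\kappa\neq0$. Put $w'_l=w_l-2d_{i_l}\kappa_l$. For $p\in Y^0$, the component of degree $\kappa$ of the identity $[\varphi(p),\varphi(y)]=0$ reads
\[
\varphi^0(p)(w)\,c(w)=c(w)\,\varphi^0(p)(w').
\]
Whenever $c(w)\neq0$, we thus have $m\zeta_w=m'\zeta_{w'}$ for some $\ell$-weights $m,m'$ of $V$. So $\zeta_w\zeta_{w'}^{-1}$ takes finitely many values on a dense open set, and is therefore constant. This contradicts \eqref{eq:exp}, because $\kappa\neq0$.

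By Lemma \ref{lem:Z}, the irreducible components of $\Sigma(J(\bi,V))$ determine $\wt\bi$ and the set of $\ell$-weights of $V$. This set determines the highest $\ell$-weight, hence $V$.
\end{proof}

\section{Growth of quotients}\label{s:growth}
The goal of this section is the following analogue of the theorem of Biswal--Sierra \cite{BS}.

\begin{Proposition}\label{prop:growth}
If $\nu$ is dominant and $J\subseteq Y_\nu$ is a non-zero ideal, then $\GKdim Y_\nu/J<\infty$.
\end{Proposition}

\begin{proof}
Assume $J\neq Y_\nu$. By Lemma \ref{lem:PBW}, $\cI=\gr J$ is a non-zero proper Poisson ideal of $S(\fa)$. It suffices to show that $S(\fa)/\cI$ has polynomial growth. Let $\theta$ be the highest root.

\emph{Step 1: $\cI$ meets $S(\fg_\theta[t])$.} The elements of $S(\fa)$ of bounded polynomial degree have bounded weights. So $\cI$ contains a non-zero weight vector $F$ killed by $\fn[t]$. Fix a basis $(y_a)$ of root and Cartan vectors of $\fg$. For $y\in\fn$,
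\[
0=\{yt^r,F\}=\sum_{k,a}\frac{\partial F}{\partial(y_at^k)}\,[y,y_a]t^{r+k}.
\]
If $r$ is large, the variables of degree at least $r$ in $t$ do not occur in $F$. Hence, for each $k$, the tensor $\sum_a\partial F/\partial(y_at^k)\otimes y_a$ is killed by $\fn$ acting on the second factor. Thus $F\in S(\fg_\theta[t])$. Being a weight vector, $F$ lies in $S^m(\fg_\theta[t])$ for some $m\geq1$.

\emph{Step 2: $\cI$ contains most of $S^m(\fa)$.} The ring $\Lambda=\C[t_1,\dots,t_m]^{\mathfrak S_m}$ acts on $S^m(\fa)=(\fa^{\otimes m})^{\mathfrak S_m}$, commuting with $\fa$. We have $S^m(\fg_\theta[t])=\Lambda e_\theta^m$, and $\fh[t]$ acts on this space by the power sums. Writing $F=F_0e_\theta^m$ with $F_0\in\Lambda$, we get
\[
F_0N\subseteq\cI,\qquad\text{where }N=U(\fa)\Lambda e_\theta^m.
\]
The $\Lambda$-module $S^m(\fa)$ is finitely generated. At a point with distinct non-zero coordinates, its fibre is the simple $\fa$-module $\fg^{\otimes m}$. So $S^m(\fa)/N$ is a torsion $\Lambda$-module. It follows that $P\cdot S^m(\fa)\subseteq\cI$ for some non-zero $P\in\Lambda$.

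\emph{Step 3: counting.} Order the variables $y_at^r$ by $r$, then by $a$. Order the monomials lexicographically, starting with the largest variable. Suppose that $r_j-r_{j+1}>\deg P$ for all $j$. Then the leading monomial of $P\cdot\prod_jy_{a_j}t^{r_j}$ is $\prod_jy_{a_j}t^{r_j+q_j}$, where $(q_1,\dots,q_m)$ is the lexicographically largest exponent of $P$.

So there is a constant $c$ with the following property. Take a monomial involving $m$ variables whose degrees in $t$ are at least $c$ and pairwise differ by at least $c$. Then it is the leading monomial of an element of $\cI$. The other monomials span $S(\fa)/\cI$, and they involve a bounded number $M$ of distinct variables. The number of those of degree at most $n$ is $O(n^{2M})$.
\end{proof}

\section{Zero divisors}\label{s:zero}
This section treats the rational primes that cannot be reduced. We first show that torsion for the $x_j$ propagates to all of $Y^+$.

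\subsection{A trace identity}
Let $\mathscr P=\C[\partial_{j,k}\mid j\in I,\ k\geq1]$, graded by $\deg\partial_{j,k}=k$. Let it act on $Y_\mu$ and its quotients by $\partial_{j,k}=\ad p_{j,k}$.

\begin{Lemma}\label{lem:height}
Let $a\in Y_\mu$. There are an integer $L$ and a homogeneous ideal $\mathfrak b\subseteq\mathscr P$ such that $\mathfrak b\cdot a=0$ and $\mathscr P/\mathfrak b$ is spanned by products of at most $L$ variables.
\end{Lemma}

\begin{proof}
Write $a$ as a sum of words in the generators. Choose $q$ such that, for each $j$, every word contains at most $q$ letters $e_{j,\bullet}$ and at most $q$ letters $f_{j,\bullet}$. Fix a word and vary the second indices of its letters $e$ and $f$. The resulting words span a quotient of a polynomial ring. By \eqref{eq:p}, $\partial_{j,k}$ acts on it as multiplication by
\[
\pi_k=\sum_sy_s^k-\sum_sy_s'^{\,k},
\]
with at most $q$ variables $y_s$ and at most $q$ variables $y'_s$.

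Put $L_0=(q+1)^2$. The Schur function of the square diagram with $L_0$ boxes vanishes when the power sums are specialized to the $\pi_k$ (see \cite[I.3, Example 23]{Mac}). In its expansion in power sums, the coefficient of $\pi_1^{L_0}$ is non-zero.

Let $k_1,\dots,k_{L_0}\geq1$. In this identity, replace every variable $y$ by $\sum_l\epsilon_ly^{k_l}$, and take the coefficient of $\epsilon_1\cdots\epsilon_{L_0}$. This expresses $\pi_{k_1}\cdots\pi_{k_{L_0}}$ as a combination of shorter products of the same total degree, with coefficients depending only on $q$. Let $\mathfrak b$ be generated by the corresponding relations among the $\partial_{j,k}$, for all $j$. We can take $L=|I|L_0$.
\end{proof}

\begin{Proposition}\label{prop:tors}
Let $A$ be a quotient of $Y_\nu$, with $\nu$ dominant. Let $T\subseteq A$ be an ideal on which left multiplication by each $e_{j,1}$ is locally nilpotent. Then, for each $a\in T$, we have $Y^+_\gamma\,a=0$ for all but finitely many weights $\gamma$. The same holds with $f_{j,1}$ and $Y^-$, and for right multiplication.
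\end{Proposition}

\begin{proof}
We may assume that $a$ is homogeneous. The $e_{j,1}$ generate a copy of $\fn$. The elements of a finite-dimensional Lie algebra that act locally finitely on a module form a subalgebra \cite{Fer}. Since $T$ is graded, each root vector $e_\beta\in\fn$ therefore satisfies $e_\beta^ka=0$ for some $k$.

Let $R=\mathscr P/\mathfrak b$ and $L$ be given by Lemma \ref{lem:height}, applied to a lift of $a$. Let $N$ be the kernel of the map
\[
Y^+\otimes R\to A,\qquad y\otimes\rho\mapsto y\,(\rho\cdot a).
\]
It is a left $Y^+$-submodule, graded by the weights of $Y^+$. It is stable under the operators $\hat\partial=\partial\otimes1+1\otimes\partial$, where $\partial$ is any of the $\partial_{j,k}$.

Filter $Y^+\otimes R$ using Lemma \ref{lem:PBW} and the grading of $R$. Then $\gr N$ is an $S(\fn[t])$-submodule of $S(\fn[t])\otimes R$, stable under the symbols of the $\hat\partial$. Here $\partial_{j,k}$ acts on $\fg_\beta[t]$ as multiplication by $\langle\varpi_j^\vee,\beta\rangle t^k$.

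Fix a positive root $\beta$, and let $e$ be the symbol of $e_\beta$. If $e^n\otimes\rho\in\gr N$, then also
\[
e^{n+1}\otimes\partial\rho=e\cdot\hat\partial(e^n\otimes\rho)-n\,\partial(e)\cdot(e^n\otimes\rho)\ \in\ \gr N .
\]
Starting from $e^k\otimes1$, we obtain $e^n\otimes R\subseteq\gr N$ for $n=k+L$.

The space of $z\in S^n(\fg_\beta[t])$ with $z\otimes R\subseteq\gr N$ is stable under all the $\partial_{j,k}$. Under the identification $S^n(\fg_\beta[t])=\C[t_1,\dots,t_n]^{\mathfrak S_n}$, these operators act by multiples of the power sums, and $e^n$ is a non-zero constant. So this space is all of $S^n(\fg_\beta[t])$.

This holds for every $\beta$. A monomial whose weight $\gamma$ has large height has many factors in some $\fg_\beta[t]$. So $\gr N$ contains $S(\fn[t])_\gamma\otimes R$ for all such $\gamma$. By induction on the filtration degree, $N$ contains $Y^+_\gamma\otimes R$.

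The proof for $Y^-$ is identical. The anti-involution gives the statements for right multiplication.
\end{proof}

\subsection{Primes that cannot be reduced}

\begin{Theorem}\label{thm:term}
Let $J\subseteq Y_\nu$ be a rational prime ideal modulo which no $x_i$ is regular. Then $J$ is the annihilator of a finite-dimensional simple module.
\end{Theorem}

\begin{proof}
Let $A=Y_\nu/J$, and let $H\subseteq A$ be the image of $Y^0$. By Lemma \ref{lem:neg}, $\nu$ is dominant. We write $Y^\pm_*$ for the augmentation ideals of $Y^\pm$.

\emph{Step 1: $f_{i,1}$ is also a zero divisor.} Choose $a\neq0$ with $x_ia=0$. Let $\delta=\ad f_{i,1}$ and $m=\langle\nu,\alpha_i\rangle$, and let $n$ be maximal with $\delta^na\neq0$. By Lemma \ref{lem:ef}, the element $0=\delta^{m+2+n}(x_ia)$ is a non-zero multiple of $f_{i,1}^{m+1}\delta^na$.

So the torsion ideals of all the $e_{i,1}$ and all the $f_{i,1}$ are non-zero. As $A$ is prime, their intersection $T$ is non-zero. By Proposition \ref{prop:tors}, each element of $T$ is killed on both sides by almost all weight spaces of $Y^+$ and of $Y^-$. In particular, the $H$-bimodule
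\[
C=\{a\in T\mid Y^+_*a=0=aY^-_*\}
\]
is non-zero.

\emph{Step 2: $H$ acts on $C$ by scalars.} We have $A=H+Y^-_*A+AY^+_*$. So, for each $y\in A$, there is $y_0\in H$ with $byc=by_0c$ for all $b,c\in C$. Let $a,b,c\in C$ and $h\in H$. Then
\[
b(ha)c=(bh)a_0c=ba_0(hc)=b(ah)c.
\]
Hence $z=ha-ah\in C$ satisfies $CzC=0$. It follows that $zAzAz=zHzHz=0$, and so $z=0$. Thus $H$ centralizes $C$.

Fix $a\in C$ non-zero. For $h\in H$ and $y\in A$, we now have $(ha)ya=hay_0a=ay(ha)$. Since $J$ is rational, $ha\in\C a$. Let $\psi$ be the resulting character of $Y^0$.

\emph{Step 3: $A$ has a faithful simple module with finitely many weights.} The left ideal $M=Aa=Y^-a$ is a module of highest $\ell$-weight $\psi$. It has finitely many weights by Step 1, and it is faithful because $A$ is prime.

The element $a$ commutes with $H$, so it preserves the top weight space $\C a$. It also kills $Y^-_*a$. Hence $aM\subseteq\C a$. If $M'\subseteq M$ is a non-zero submodule, then $aM'\neq0$ by primeness, and so $a\in M'$. Thus $M$ is simple.

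\emph{Step 4: $M$ is finite-dimensional.} A weight space of minimal height is a simple $Y^0$-module. So it is spanned by a vector $v$ of some $\ell$-weight $\psi'$, and $M=Y^+v$.

Let $M_\gamma$ be any weight space. It is spanned by words in the $f$'s applied to $a$. So, as a $Y^0$-module, it is a quotient of a finite sum of rings $\C[y_1,\dots,y_n]$, one for each sequence of colours $(j_1,\dots,j_n)$. Here $p_{j,k}$ acts by $\psi(p_{j,k})-\sum_{j_s=j}y_s^k$. Therefore $M_\gamma$ is a finitely generated module over a finitely generated quotient of $Y^0$. Each point $\chi$ of its support satisfies
\[
P^\chi_j=P^\psi_j-\sum_{j_s=j}e^{y_st}
\]
for some $y_s\in\C$. Using $M=Y^+v$ instead, we find that $P_j^\chi-P^{\psi'}_j$ is a finite sum of exponentials with positive coefficients. Hence the $y_s$ of colour $j$ occur among the exponents of the fixed series $P_j^\psi-P_j^{\psi'}$. So $M_\gamma$ has finite support, and is finite-dimensional.
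\end{proof}

\section{Proof of the classification}\label{s:proof}

\begin{Proposition}\label{prop:exist}
Every non-zero rational prime ideal $J$ of $Y_\mu$ has the form $J(\bi,V)$.
\end{Proposition}

\begin{proof}
By Proposition \ref{prop:red}, a reduction of a non-zero rational prime is again a non-zero rational prime. As long as the current coweight $\mu'$ is not dominant, reduce at a node $i$ with $\langle\mu',\alpha_i\rangle<0$. This is allowed by Lemma \ref{lem:neg}.

To see that this stops, fix a dominant $\nu_0\geq\mu$. If $\mu'\leq\nu_0$ and $\langle\mu',\alpha_i\rangle<0$, then $\alpha_i^\vee$ occurs in $\nu_0-\mu'$. So $\mu'+\alpha_i^\vee\leq\nu_0$. We therefore reach a non-zero rational prime $J_1\subseteq Y_{\nu_1}$ with $\nu_1$ dominant.

Now continue to reduce at arbitrary nodes, as long as some $x_i$ is regular. If $n$ further reductions are possible, then $Y_{\nu_1}/J_1$ contains a polynomial algebra in $n$ variables, by Proposition \ref{prop:red}(5). So $n$ is bounded, by Proposition \ref{prop:growth}. At the end of the process, Theorem \ref{thm:term} applies.
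\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We show that $J(\bi,V)=J(\bi',V)$ if $\wt\bi=\wt\bi'$, by induction on the length of $\bi$. The node $i_1$ occurs in $\bi'$. So $x_{i_1}$ is regular modulo $J(\bi',V)$, by Proposition \ref{prop:red}(4).

The ideal $J(\bi',V)$ is a non-zero rational prime, and hence so is its reduction at $i_1$. By Proposition \ref{prop:exist}, this reduction is $J(\bj,V')$ for some $\bj$ and $V'$. Thus $J(\bi',V)=J(i_1\bj,V')$. Proposition \ref{prop:Sigma} gives $V'\cong V$ and $\wt\bj=\wt\bi-\alpha^\vee_{i_1}$. By induction, $J(\bj,V)=J((i_2,\dots,i_n),V)$, and the claim follows.

So $J_\mu(V)$ is well defined, and it is primitive. The map $V\mapsto J_\mu(V)$ is injective with non-zero values by Proposition \ref{prop:Sigma}. It is surjective by Lemma \ref{lem:rat} and Proposition \ref{prop:exist}.

Finally, let $\psi$ be an $\ell$-weight that is not a tuple of rational functions. Then $\psi\in\Sigma(\Ann L(\psi))$, whereas each set $\Sigma(J_\mu(V))$ consists of tuples of rational functions. Hence $\Ann L(\psi)=0$.
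\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Apply Proposition \ref{prop:red} $n$ times. Inverting successively $x_{i_1},\dots,x_{i_n}$ turns $Y_\mu/J_\mu(V)$ into $D_{i_1}\otimes\dots\otimes D_{i_n}\otimes\End V$. So $Y_\mu/J_\mu(V)$ is an order in the algebra of matrices of size $\dim V$ over the $n$th Weyl skew field. Inverting a regular and locally ad-nilpotent element does not change the Gelfand--Kirillov dimension \cite[Theorem 4.9]{KL}.
\end{proof}

\begin{Corollary}\label{cor:incl}
Let $V$ and $V'$ be finite-dimensional simple modules over $Y_\nu$ and $Y_{\nu'}$, with $\nu,\nu'\geq\mu$. Then $J_\mu(V')\subseteq J_\mu(V)$ if and only if $\nu\leq\nu'$ and $J_\nu(V')V=0$.
\end{Corollary}

\begin{proof}
The inclusion implies $\Sigma(J_\mu(V))\subseteq\Sigma(J_\mu(V'))$, and so $\nu\leq\nu'$ by Lemma \ref{lem:Z}. If $\nu\leq\nu'$, choose the word defining $J_\mu(V')$ so that it begins with the word defining $J_\mu(V)$. Then use that reduction is an isomorphism of posets.
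\end{proof}

\section{Truncations and category $\cO$}\label{s:O}
From now on $\fg$ is simply-laced, and we use the notation of \cite{KLLPW}. In particular, $\sP_{i,a}$ is the $\ell$-weight whose only non-trivial component is $u-a$, at the node $i$. A set of parameters $\bR$ of coweight $\la$ gives the polynomial $\ell$-weight $\sP_\bR$. Our $\zeta_{i,w}$ is the inverse of the monomial $z_{i,w}$ of \cite{KLLPW}.

\subsection{Truncations}
For $\mu\leq\la$, the truncation $Y^\la_\mu(\bR)$ is the image of the GKLO map. This map takes values in a domain of difference operators in $n=\htt(\la-\mu)$ variables $w$, and $Y^0$ acts through the $\ell$-weight $\sP_\bR\zeta_w$ \cite[\S3.2]{KLLPW}.

\begin{proof}[Proof of Theorem \ref{C}]
(1) Let $K$ be the kernel of $Y_\mu\twoheadrightarrow Y^\la_\mu(\bR)$. It is completely prime, and $\Sigma(K)=\sP_\bR Z_{\la-\mu}$. The truncation is a quantized Coulomb branch. So inverting the non-zero symmetric polynomials in $w$ turns it into the algebra of invariants of $\C(w)\rtimes\Z^n$ under a product of symmetric groups \cite[\S5]{BFN18}.

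That algebra is simple with centre $\C$. Hence the skew field of fractions of $Y^\la_\mu(\bR)$ has centre $\C$. If $a\neq0$ and $ayb=bya$ for all $y$, then $a^{-1}b$ is central. So $K$ is rational, and $K=J_\mu(V)$ for some $V$ by Proposition \ref{prop:exist}. Proposition \ref{prop:Sigma} and Lemma \ref{lem:Z} then give $V=L(\sP_\bR)$.

By Theorem \ref{B}, $J_\mu(V)$ is completely prime exactly when $\dim V=1$. In that case the $e$'s and $f$'s act on $V$ by zero. So the $h_i(u)$ act by polynomials, and $V$ is of the form $L(\sP_\bR)$.

(2) By (1) and Corollary \ref{cor:incl}, for a finite-dimensional simple $Y_\nu$-module $V$,
\begin{equation}\label{eq:desc}
J_\mu(V)\supseteq\Ker\big(Y_\mu\twoheadrightarrow Y^\la_\mu(\bR)\big)\iff\nu\leq\la\text{ and }V\text{ descends to }Y^\la_\nu(\bR).
\end{equation}
Every such $V$ descends to some truncation \cite[Corollary 4.26]{KLLPW}. Now apply Theorem \ref{A}.

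(3) By \eqref{eq:desc}, the primitive ideals of $Y^\la_\mu(\bR)$ correspond to the finite-dimensional simple objects of the categories $\cO^\la_\nu(\bR)$ with $\mu\leq\nu\leq\la$. These objects are labelled by the highest elements of $\cB(\la,\bR)$ of weight $\nu$ (see \cite{KTWWY} and \cite[Theorem 4.25, Corollary 7.7]{KLLPW}).
\end{proof}

Combining part (3) with the description of maximally singular parameters in \cite[Theorem 2.15]{KLLPW}, we obtain:

\begin{Corollary}
Let $\bR$ be integral. The algebras $Y^\la_\mu(\bR)$ are simple for all $\mu\leq\la$ if and only if $\bR$ is given by a height function.
\end{Corollary}

\subsection{Annihilators in category $\cO$}
For a coloured multiset $\bS$ of complex numbers, let $\zeta_\bS$ be the corresponding product of the $\zeta_{i,w}$. We use the following facts for integral $\bR$. They come from \cite{KTWWY} and \cite[\S\S4, 6 and Lemma 7.1]{KLLPW}.
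\begin{enumerate}
\item[(O1)] The $\ell$-weights of an object of $\cO^\la_\mu(\bR)$ have the form $\sP_\bR\zeta_\bS$, where the multisets $\bS$ consist of integers and are uniformly bounded above. The dimensions of the $\ell$-weight spaces are bounded.
\item[(O2)] Exact functors $\cE_i,\cF_i$ give a categorical $\fg^\vee$-action on $\bigoplus_\mu\cO^\la_\mu(\bR)$. The socles of the $\cE_iL$ and the tops of the $\cF_iL$, for $L$ simple, define the crystal $\cB(\la,\bR)$. Its highest elements are the finite-dimensional simple modules.
\item[(O3)] Let $w$ be an integer of the parity of $i$, smaller than all entries of $\bR$ and $\bS$. Then the multiplicity of $\sP_\bR\zeta_\bS$ in $\cE_iM$ equals that of $\sP_\bR\zeta_\bS\zeta_{i,w}$ in $M$.
\end{enumerate}
Write $\cE_\bi=\cE_{i_n}\cdots\cE_{i_1}$ and $\cF_\bi=\cF_{i_1}\cdots\cF_{i_n}$. Let $\Sigma(M)$ be the Zariski closure of the set of $\ell$-weights of $M$. If the $\ell$-weight spaces of $M$ have bounded dimension, then $\Sigma(M)=\Sigma(\Ann M)$.

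\begin{proof}[Proof of Theorem \ref{D}]
(1) Choose integral $\bR$ such that $L=L(\psi)$ lies in $\cO^\la_\mu(\bR)$. By Theorem \ref{A}, $\Ann L=J_\mu(V)$ for some $Y_\nu$-module $V$. Put $\beta=\nu-\mu$. By (O1) and Proposition \ref{prop:Sigma},
\[
\Sigma(L)=\bigcup_mmZ_\beta,
\]
where $m$ runs over the $\ell$-weights of $V$.

Let $U=L(\psi^{\rm top})$, and let $\bj$ be a path from $\psi$ to $\psi^{\rm top}$ in the crystal. By (O2), $U$ is a submodule of $\cE_\bj L$, and $L$ is a quotient of $\cF_\bj U$. By (O3), $\psi^{\rm top}\zeta_w$ is an $\ell$-weight of $L$ for a Zariski dense set of $w$. Hence $\psi^{\rm top}Z_{\wt\bj}\subseteq\Sigma(L)$. By Lemma \ref{lem:Z}, $\wt\bj\leq\beta$, and $\psi^{\rm top}$ is an $\ell$-weight of $V$ if equality holds.

Conversely, let $\psi_V$ be the highest $\ell$-weight of $V$. By \eqref{eq:desc}, $\psi_V=\sP_\bR\zeta_\bS$ for some $\bS$. The $\ell$-weights of $L$ that lie on the component $\psi_VZ_\beta$ are Zariski dense in it. They have the form $\psi_V\zeta_w$, with the $w_l$ integral and bounded above. By density, one of them has distinct entries $w_l$, all smaller than those of $\bR$ and $\bS$. So (O3) shows that $\psi_V$ is an $\ell$-weight of $\cE_\bi L$, for some word $\bi$ of weight $\beta$.

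The module $\cE_\bi L$ is a non-zero quotient of $\cE_\bi\cF_\bj U$. Since $[U]$ is a highest weight vector and $\wt\bi\geq\wt\bj$, we must have $\wt\bi=\wt\bj$, and $[\cE_\bi\cF_\bj U]$ is a multiple of $[U]$. So $\psi_V$ is an $\ell$-weight of $U$, and $\psi^{\rm top}$ is an $\ell$-weight of $V$. Hence $U\cong V$.

(2) By \cite[\S5.3]{KLLPW}, each simple object $L$ of $\cO_\mu$ is a tensor product of spectral shifts $L_c$ of integral simple modules, one for each integrality class $c$. Conversely, every such tensor product is simple.

Let $\mu_c$ be the shift of $L_c$. Let $U_c$ be the finite-dimensional module attached to $L_c$ in (1), and let $\nu_c$ be its shift. The $\ell$-weights of $L$ factor uniquely along the classes, so their multiplicities are bounded. By (1) and the multiplicativity of $\ell$-characters,
\[
\Sigma(\Ann L)=\prod_c\Sigma(L_c)=\Sigma\big(J_\mu(\textstyle\bigotimes_cU_c)\big).
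\]
Thus $\Ann L=J_\mu(\bigotimes_cU_c)$, by Theorem \ref{A} and Proposition \ref{prop:Sigma}.

Now write a given $V$ as $\bigotimes_cU_c$. The component of $U_c$ in the monomial crystal is the crystal of $V(\nu_c)$. So $J_\mu(V)$ is the annihilator of a simple object of $\cO_\mu$ if and only if $\mu=\sum_c\mu_c$, with each $\mu_c$ a weight of $V(\nu_c)$. This holds exactly when $\mu$ is a weight of $V(\nu)$, because $\bigotimes_cV(\nu_c)$ and $V(\nu)$ have the same set of weights. Finally, a dominant $\mu\leq\nu$ is always a weight of $V(\nu)$.
\end{proof}

\end{document}
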